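\documentclass[12pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{bem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}_n}
\newcommand{\B}{\mathcal{B}_n}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Weakly Bianchi-convex sets and the curvature conditions\\ preserved by the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

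\begin{document}
\maketitle

\begin{abstract}
We extend Beitz's maximum principle for Bianchi-convex sets from star-shaped sets to all open sets and to all closed sets with Lipschitz boundary, and we prove a converse. Under a mild hypothesis, such a set is preserved by the Ricci flow if and only if it is weakly Bianchi-convex and invariant under Hamilton's ODE. It follows that neither positive sectional curvature nor pointwise $1/4$-pinching is preserved on $S^n$ for any $n\geq4$.
\end{abstract}

\section*{Introduction}

Most applications of the Ricci flow start from a curvature condition which the flow is known to preserve. The aim of this paper is to determine which conditions have this property.
\medskip

Along a solution of $\frac{\partial}{\partial t}g_t=-2\,\mathrm{ric}_{g_t}$, the curvature operator $Rm$ satisfies a heat equation whose reaction term defines the ordinary differential equation
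\begin{align}\label{ODE}
R'=Q(R):=R^2+R^\#
\end{align}
on the space $\A$ of algebraic curvature tensors. Hamilton \cite{Ha} proved that the Ricci flow on compact manifolds preserves every closed, convex, $O(n)$-invariant set $\Omega\subseteq\A$ which is invariant under \eqref{ODE}. The sphere theorems of B\"ohm and Wilking \cite{BW08} and of Brendle and Schoen \cite{BS} rest on this result.

Beitz \cite{Be} noticed that convexity is more than the proof needs, because $\nabla Rm$ obeys the second Bianchi identity. She called a closed set with smooth boundary \emph{Bianchi-convex} if its second fundamental form, taken with respect to the outer normal, satisfies $\sum_i\mathrm{II}(T_i,T_i)\leq0$ for all tangent tuples $(T_1,\dots,T_n)$ obeying that identity. For non-smooth sets she used supporting hypersurfaces. Her main theorem replaces convexity in Hamilton's result by Bianchi-convexity, at the price of a global assumption: $\Omega$ has to be uniformly transversally star-shaped with respect to a multiple of the identity $I$.
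\medskip

We relax both hypotheses. A set is \emph{weakly Bianchi-convex} if the inequality above holds for hypersurfaces which touch its boundary from the inside (Definition \ref{defweak}). In place of star-shapedness we use the \emph{cone condition} (Definition \ref{defcone}). This is a local property, which holds whenever $\Omega$ is locally the epigraph of a Lipschitz function. In particular it is automatic for smoothly bounded domains. For open sets we need no regularity at all.

\begin{thmA}
Let $\Omega\subseteq\A$ be $O(n)$-invariant, weakly Bianchi-convex and invariant under \eqref{ODE}. If $\Omega$ is open, or if $\Omega$ is closed and satisfies the cone condition, then $\Omega$ is invariant under the Ricci flow. In the closed case, $\Omega$ is also preserved by all complete solutions along which $Rm$, $\nabla Rm$ and $\nabla^2Rm$ are bounded.
\end{thmA}

Beitz's theorem is a special case, by Lemmas \ref{starcone} and \ref{strongweak}. Theorem A also applies to sets which are not star-shaped with respect to any point (Proposition \ref{wavy}). Some substitute for star-shapedness is unavoidable: if that hypothesis is simply deleted from her theorem, Berger spheres give a counterexample (Proposition \ref{berger}).

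Our second result shows that the two main hypotheses of Theorem A are optimal.

\begin{thmB}
Let $\Omega\subseteq\A$ be $O(n)$-invariant, and either open, or closed and satisfying the cone condition. Assume that the interior $U$ of $\Omega$ is connected, and that $M$ is a compact $n$-manifold admitting a metric with curvature in $U$. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $\Omega$ is invariant under the Ricci flow on all compact $n$-manifolds.
\item[(ii)] $\Omega$ is invariant under the Ricci flow on $M$.
\item[(iii)] $\Omega$ is weakly Bianchi-convex and invariant under \eqref{ODE}.
\end{enumerate}
\end{thmB}

If $U$ contains a multiple of $I$, one can take a compact space form for $M$. For reaction-diffusion systems with unconstrained initial data, converses of this kind go back to Chueh, Conley and Smoller \cite{CCS}. Here the initial datum has to be the curvature of a metric on a compact manifold, and to our knowledge the converse was open even for convex cones. Richard \cite[Section 1.2]{Ri} points out that such a cone might be preserved by the flow without being preserved by \eqref{ODE}. This does not happen.

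\begin{corC}
A closed, convex, $O(n)$-invariant subset of $\A$ with non-empty interior is invariant under the Ricci flow if and only if it is invariant under \eqref{ODE}.
\end{corC}

Theorem B also turns algebraic computations into examples on compact manifolds. For $0<\delta<1$, call a metric \emph{weakly $\delta$-pinched} if $\delta\sec(\sigma)\leq\sec(\sigma')$ for any two planes $\sigma,\sigma'$ tangent at the same point, and \emph{strictly $\delta$-pinched} if the inequality is always strict.

\begin{corD}
For every $n\geq4$, the sphere $S^n$ carries
\begin{enumerate}
\item[(a)] a metric with $\sec>0$ whose Ricci flow develops negative sectional curvature;
\item[(b)] a metric with $\mathrm{ric}>0$ whose Ricci flow develops negative Ricci curvature;
\item[(c)] a strictly $\delta$-pinched metric whose Ricci flow ceases to be weakly $\delta$-pinched, for any given $\delta\in(0,1)$ if $n\geq5$, and for any given $\delta\in(0,\frac12)$ if $n=4$.
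\end{enumerate}
The same is true for every compact $n$-manifold admitting a metric with the respective initial property.
\end{corD}

Examples as in (a) had been found only in dimensions $4,6,7,12,13$ and $24$, by Bettiol and Krishnan \cite{BK23}, B\"ohm and Wilking \cite{BW07}, Cheung and Wallach \cite{CW}, and Gonz\'alez-\'Alvaro and Zarei \cite{GZ}. They were expected to exist for all $n\geq4$; see the introduction of \cite{DGZ}. The loss of \emph{non-negative} sectional or Ricci curvature on particular compact manifolds was known in all dimensions $n\geq4$ \cite{BK19,Ma}, and examples as in (b) on other manifolds appear in \cite{BW07}.
\medskip

Section 1 contains the algebra of the second Bianchi identity. Section 2 treats the cone condition and invariance under \eqref{ODE}. In Section 3 we define weakly Bianchi-convex sets and give the two examples mentioned above. Theorem A is proved in Section 4. Theorem B and the corollaries are proved in Section 5, where the main outside input is Gromov's local flexibility lemma, as established by B\"ar and Hanke \cite{BH}.

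\section{Preliminaries}

In this section we fix conventions and prove two algebraic lemmas. Throughout, $n\geq2$, and manifolds are connected and without boundary.

\subsection{Curvature tensors and the second Bianchi identity}

The space $\A$ consists of the self-adjoint endomorphisms of $\Lambda^2\R^n$ which satisfy the first Bianchi identity. We also view them as bilinear forms, and we use the inner product $\ip RS=\tr(RS)$. Open balls are denoted by $B_r(\cdot)$ and closed balls by $\overline B_r(\cdot)$.

Let $\B$ be the space of linear maps $T\colon\R^n\to\A$ such that
\[
T(u)(v\wedge w)+T(v)(w\wedge u)+T(w)(u\wedge v)=0\qquad\text{for all }u,v,w\in\R^n.
\]
We write $T_i=T(e_i)$ and $|T|^2=\sum_i|T_i|^2$. For a bilinear form $H$ on $\A$, the sum $\sum_iH(T_i,T_i)$ does not depend on the orthonormal basis $(e_i)$. In any orthonormal frame, the covariant derivative of the curvature of a metric lies in $\B$.

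For $\xi,\eta\in\R^n$ let $\tau(\xi,\eta):=(\xi\wedge\eta)\otimes(\xi\wedge\eta)\in\A$, so that $\ip\nu{\tau(\xi,\eta)}=\nu(\xi\wedge\eta,\xi\wedge\eta)$ for $\nu\in\A$. The map $\xi\otimes\tau(\xi,\eta)\colon u\mapsto\ip\xi u\,\tau(\xi,\eta)$ belongs to $\B$, because $\xi\wedge\xi\wedge\eta=0$.

\begin{lem}\label{alg}
\begin{enumerate}
\item[(a)] The tensors $\tau(\xi,\eta)$ span $\A$, and the maps $\xi\otimes\tau(\xi,\eta)$ span $\B$.
\item[(b)] For $\nu\in\A\setminus\{0\}$, the set $X_\nu$ of all $\xi$ such that $\ip\nu{\tau(\xi,\eta)}\neq0$ for some $\eta$ is open and non-empty.
\item[(c)] There is a constant $c_n$ such that for each unit vector $\nu\in\A$ and each $a\in\R^n$ some $P\in\B$ satisfies $\ip\nu{P_i}=a_i$ for all $i$ and $|P|\leq c_n|a|$.
\end{enumerate}
\end{lem}

\begin{proof}
A curvature tensor is determined by its sectional curvatures. This gives (b) and the first half of (a). For the second half, write $T(\zeta;u,v,y,z)=T(\zeta)(u\wedge v,y\wedge z)$, and suppose that $T\in\B$ is orthogonal to all $\xi\otimes\tau(\xi,\eta)$. Then $T(\xi;\xi,\eta,\xi,\eta)\equiv0$. Put $\alpha=T(\zeta;\xi,\eta,\xi,\eta)$. Differentiating with respect to $\xi$ in the direction $\zeta$, and then exchanging $\xi$ and $\eta$, we get
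\[
T(\xi;\zeta,\eta,\xi,\eta)=T(\eta;\zeta,\xi,\eta,\xi)=-\alpha/2.
\]
The second Bianchi identity now gives $0=\alpha+T(\xi;\eta,\zeta,\xi,\eta)+T(\eta;\zeta,\xi,\xi,\eta)=2\alpha$. So all sectional curvatures of $T(\zeta)$ vanish, and $T=0$.

The image of the linear map $\B\to\R^n$, $P\mapsto(\ip\nu{P_i})_i$, contains $X_\nu$, so this map is onto. The norm of its least-norm right inverse depends continuously on $\nu$, and hence is bounded on the unit sphere. This proves (c).
\end{proof}

\subsection{The linearized curvature}

As in \cite{Be}, we normalize $Rm$ so that it equals $2I$ on the unit sphere. Let $g_{\rm eu}$ be the Euclidean metric on $\R^n$. For a field $h$ of symmetric $2$-tensors put $\Lin h:=\frac d{ds}\big|_{s=0}Rm_{g_{\rm eu}+sh}$. The coordinate formula for the curvature shows that $\Lin$ is a homogeneous second order operator with constant coefficients, and that
\begin{align}\label{symbol}
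\Lin\big(F(\ip\xi x)\,\eta\otimes\eta\big)=-F''(\ip\xi x)\,\tau(\xi,\eta).
\end{align}
If $g=g_{\rm eu}+O(|x|^2)$, then $Rm_g(0)=\Lin g(0)$ and $\nabla Rm_g(0)=\partial\Lin g(0)$. Moreover, $\nabla^2Rm_g(0)-\partial^2\Lin g(0)$ depends only on the $3$-jet of $g$ at $0$.

Parts (a) and (b) of the next lemma are classical, cf.\ \cite{KB}. All tensor fields in it have homogeneous polynomial coefficients.

\begin{lem}\label{jets}
\begin{enumerate}
\item[(a)] For $V\in\A$ there is $q_V$ of degree two, depending linearly on $V$, with $\Lin q_V=V$.
\item[(b)] For $T\in\B$ there is $h$ of degree three with $\Lin h(x)=T(x)$.
\item[(c)] For $\nu\in\A\setminus\{0\}$, every quadratic form on $\R^n$ equals $\ip\nu{\Lin h}$ for some $h$ of degree four.
\end{enumerate}
\end{lem}

\begin{proof}
Use \eqref{symbol} with $F(s)=s^2,s^3,s^4$. Then (a) and (b) follow from Lemma \ref{alg}(a). Part (c) follows since the squares $\ip\xi x^2$, with $\xi$ in the open set $X_\nu$, span all quadratic forms.
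\end{proof}

\subsection{The evolution of the curvature}

Along a Ricci flow we differentiate in time using the metric connection $\nabla_tX=\partial_tX-\mathrm{Ric}(X)$, and we write $\Box=\nabla_t-\Delta$. Frames which are parallel in time remain orthonormal, and by \cite{Ha}
\begin{align}\label{PDE}
\Box Rm=Q(Rm).
\end{align}
The following standard facts about $Q$ are needed only for the examples. If $E\perp I$ has traceless Ricci part $Z$, then by \cite[Lemma 2.1]{BW08}
\begin{align}\label{QI}
Q(sI+E)=(n-1)s^2I+(n-2)sZ+Q(E).
\end{align}
If $R=\sum_{i<j}k_{ij}\,\tau(e_i,e_j)$ with $k_{ij}=k_{ji}$, then $Q(R)$ is diagonal as well, with entries
\begin{align}\label{Qdiag}
Q_{ij}=k_{ij}^2+\sum_{l\neq i,j}k_{il}k_{jl}.
\end{align}
Finally, $Q$ commutes with the extension by zero $\mathcal A_m\to\A$ for $m\leq n$.

\section{Curvature conditions, cones and ODE-invariance}

Here we introduce the regularity condition which replaces star-shapedness, and we describe the failure of ODE-invariance in terms of test functions.

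\subsection{Curvature conditions}

Orthonormal frames transfer an $O(n)$-invariant set $\Omega\subseteq\A$ to each fibre of the bundle of algebraic curvature tensors of a Riemannian manifold. We denote these copies by $\Omega$ too; they are preserved by parallel transport in space and in time. A metric \emph{satisfies} $\Omega$ if $Rm\in\Omega$ at every point. The set $\Omega$ is \emph{invariant under the Ricci flow on $M$} if every solution on $M$ which satisfies $\Omega$ initially does so at all later times. If no manifold is named, this is required for all compact $n$-manifolds.

\subsection{The cone condition}

\begin{deff}\label{defcone}
Let $\Omega\subseteq\A$ be closed and $\delta>0$. A pair $(R_0,v)\in\A\times\A$ is \emph{$\delta$-good} if
\[
R+sB_\delta(v)\subseteq\Omega\qquad\text{for all }R\in\Omega\cap B_\delta(R_0)\text{ and }s\in[0,\delta].
\]
We say that $\Omega$ satisfies the \emph{cone condition} if for each $R_0\in\partial\Omega$ there are $v$ and $\delta$ such that $(R_0,v)$ is $\delta$-good.
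\end{deff}

These are the epi-Lipschitzian sets of Rockafellar \cite{Ro}. Such a set is the closure of its interior. Local epigraphs of Lipschitz functions satisfy the cone condition. So does a closed convex set with an interior point $S$, with $v=S-R_0$.

In \cite{Be}, a closed set $\Omega$ is called \emph{uniformly transversally star-shaped} with respect to $S$ if every compact set $K$ admits an $r>0$ with this property: for each $R\in K\cap\partial\Omega$, the inclusion $R+\eps B_r(S-R)\subseteq\Omega$ holds for all sufficiently small $\eps\geq0$.

\begin{lem}\label{starcone}
A uniformly transversally star-shaped set satisfies the cone condition.
\end{lem}

\begin{proof}
Let $R_0\in\partial\Omega$ and $v=S-R_0$, and take $r\leq1$ for $K=\overline B_1(R_0)$. Choose $\delta>0$ with $\delta(1+|v|+\delta)<r/2$. For $R\in\Omega\cap B_\delta(R_0)$ and $u\in B_\delta(v)$, the segment $R+[0,\delta]u$ lies in $B_{r/2}(R_0)$. Suppose that it leaves $\Omega$, and let $R_*\in\partial\Omega$ be the endpoint of its maximal initial part in $\Omega$. Then $|u-(S-R_*)|\leq|u-v|+|R_*-R_0|<r$. So the segment stays in $\Omega$ beyond $R_*$, a contradiction.
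\end{proof}

\begin{lem}\label{field}
Let $\Omega$ be closed and $O(n)$-invariant and satisfy the cone condition. Then there is a smooth $O(n)$-equivariant map $V\colon\A\to\A$ such that for each compact $K\subseteq\A$ there is a $\delta\in(0,1)$ for which all pairs $(R_0,V(R_0))$, $R_0\in K$, are $\delta$-good.
\end{lem}

\begin{proof}
Let $H(R_0)$ be the set of all $v$ such that $(R_0,v)$ is $\delta$-good for some $\delta$. It is non-empty by assumption if $R_0\in\partial\Omega$, and equals $\A$ otherwise. It is convex, as one sees by writing
\[
R+s\big(\theta v_1+(1-\theta)v_2+e\big)=\big(R+\theta s(v_1+e)\big)+(1-\theta)s(v_2+e)
\]
for small $s$ and $e$. If a pair is $\delta$-good, then all pairs within distance $\delta/2$ of it are $\delta/2$-good. So a partition of unity yields a smooth map $V$ with $V(R_0)\in H(R_0)$ for all $R_0$. Since $H$ is equivariant and has convex values, we may average $V$ over $O(n)$. The uniformity of $\delta$ follows by compactness.
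\end{proof}

\subsection{Invariance under the ordinary differential equation}

A set is \emph{invariant under} \eqref{ODE} if solutions starting in it remain in it in forward time. The time-$t$ maps of \eqref{ODE} are homeomorphisms between open sets. Hence the interior and the closure of an invariant set are invariant.

\begin{deff}
Let $U\subseteq\A$ be open and $R\in\partial U$. An \emph{inner test function} for $U$ at $R$ is a smooth function $\phi$, defined near $R$, with $\phi(R)=0$, $|\nabla\phi(R)|=1$ and $\{\phi<0\}\subseteq U$.
\end{deff}

The next lemma is a version of Bony's invariance criterion \cite{Bony}.

\begin{lem}\label{bony}
If an open set $U$ is not invariant under \eqref{ODE}, then it has an inner test function $\phi$ at some $S\in\partial U$ with $\ip{\nabla\phi(S)}{Q(S)}>0$.
\end{lem}

\begin{proof}
Let $R(t)$, $t\in[0,t_1]$, be a solution with $R(0)\in U$ and $R(t_1)\notin U$. Let $L$ be a Lipschitz constant for $Q$ on the closed $1$-neighbourhood of its image. Put $r(t)=\eps e^{-(L+1)t}$, with $\eps\in(0,1)$ so small that $\overline B_\eps(R(0))\subseteq U$. Let $t_0>0$ be the first time at which $\overline B_{r(t)}(R(t))$ contains a point $S\notin U$. The open ball still lies in $U$ at time $t_0$. Thus $\phi(Y)=|Y-R(t_0)|-r(t_0)$ is an inner test function at $S$; let $\nu=\nabla\phi(S)$. The function $|S-R(t)|-r(t)$ is positive for $t<t_0$ and vanishes at $t_0$. Differentiating at $t_0$ gives $\ip\nu{Q(R(t_0))}\geq(L+1)r(t_0)$. Hence $\ip\nu{Q(S)}\geq r(t_0)>0$.
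\end{proof}

\section{Weakly Bianchi-convex sets}

We now define the convexity notion of Theorems A and B, compare it with that of \cite{Be}, and discuss two examples.

\subsection{Definition and comparison with Bianchi-convexity}

The definition is modelled on that of a viscosity solution.

\begin{deff}\label{defweak}
An open set $U\subseteq\A$ is \emph{weakly Bianchi-convex} if
\[
\sum_{i=1}^n\Hess_R\phi(T_i,T_i)\geq0
\]
for every $R\in\partial U$, every inner test function $\phi$ at $R$, and every $T\in\B$ with $d\phi_R(T_i)=0$ for all $i$. A closed set is weakly Bianchi-convex if its interior is.
\end{deff}

Beitz calls a closed set $\Omega$ \emph{Bianchi-convex} if for all $R\in\partial\Omega$ and $\eps>0$ there is a hypersurface $N\ni R$ with the following two properties. Its signed distance function $r^N$ is non-positive on $\Omega$ near $R$. At every point of $N$, its second fundamental form $\mathrm{II}=-\Hess r^N$ satisfies $\sum_i\mathrm{II}(T_i,T_i)\leq\eps|T|^2$ for all $T\in\B$ tangent to $N$. Closed convex sets are Bianchi-convex.

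\begin{lem}\label{strongweak}
Bianchi-convex sets are weakly Bianchi-convex. For closed domains with smooth boundary the two notions agree.
\end{lem}

\begin{proof}
Let $\phi$ be an inner test function at $R$ for the interior of $\Omega$, and let $\eps$ and $N$ be as above. Near $R$ we have $r^N\leq0$ on $\{\phi\leq0\}$, with equality at $R$. Hence $\nabla r^N=\nabla\phi$ at $R$, and $\Hess_Rr^N\leq\Hess_R\phi$ on $T_RN$. So $\sum_i\Hess_R\phi(T_i,T_i)\geq-\eps|T|^2$ for tangent $T\in\B$, and $\eps$ was arbitrary. For a smooth domain, the signed distance from $\partial\Omega$ is itself an inner test function, which gives the converse.
\end{proof}

\subsection{Two examples}

The first example satisfies the hypotheses of Theorem A, but not those of Hamilton's or Beitz's theorem. We write $R=sI+E$ with $E\perp I$.

\begin{prop}\label{wavy}
Let $n\geq3$, and put $f(s)=\eps s^2\big(2+\sin(\frac1n\log s)\big)$ for $s>0$ and $f(0)=0$. For small $\eps>0$, the closed set
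\[
\Omega=\{sI+E\mid s\geq0,\ |E|^2\leq f(s)\}
\]
is Bianchi-convex, is invariant under \eqref{ODE} and satisfies the cone condition. It is not star-shaped with respect to any point.
\end{prop}

\begin{proof}
We have $\eps s^2\leq f\leq3\eps s^2$, $sf'/f\geq2-\frac1n$ and $|f''|\leq8\eps$. In particular $(\sqrt f)'\geq\sqrt\eps/2$. So $\Omega$ is the epigraph of a Lipschitz function of $E$, and the cone condition holds. Let $\psi=|E|^2-f(s)$.

Let $T\in\B$ and $T_i=s_iI+E_i$. If all $E_i$ vanish, the second Bianchi identity for three distinct indices forces all $s_i$ to vanish. Hence $\sum_is_i^2\leq C\sum_i|E_i|^2$ with $C=C(n)$, and for small $\eps$
\[
\sum_i\Hess\psi(T_i,T_i)=2\sum_i|E_i|^2-f''\sum_is_i^2\geq0.
\]
At the origin, $\{s=0\}$ is a supporting hyperplane. So $\Omega$ is Bianchi-convex.

By \eqref{QI}, solutions of \eqref{ODE} satisfy $s'=(n-1)s^2+O(|E|^2)$ and $(|E|^2)'\leq2(n-2)s|E|^2+O(|E|^3)$. On $\partial\Omega\setminus\{0\}$ this gives
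\[
\psi'\leq sf\Big(2(n-2)-\big(2-\tfrac1n\big)(n-1)+O(\sqrt\eps)\Big)=-sf\Big(1+\tfrac1n+O(\sqrt\eps)\Big)<0.
\]
Since the origin is a stationary point, $\Omega$ is invariant under \eqref{ODE}.

Finally, $e^{2\pi n}\Omega=\Omega$. If $\Omega$ were star-shaped with respect to $S$, it would be so with respect to all $e^{-2\pi nk}S$, and hence, being closed, with respect to $0$. Then $f(s)/s^2$ would be non-increasing, which it is not.
\end{proof}

The second example shows that the cone condition cannot be omitted from Theorem A, even if Bianchi-convexity is understood in the sense of \cite{Be}.

\begin{prop}\label{berger}
There is a closed, $O(3)$-invariant, Bianchi-convex set $\Omega\subseteq\mathcal A_3$ which is invariant under \eqref{ODE} but not under the Ricci flow.
\end{prop}

\begin{proof}
Let $g$ be a Berger metric on $S^3$, obtained by shrinking the Hopf circles. Its curvature operator has constant eigenvalues $(\lambda,\lambda,\lambda+b)$ with $\lambda,b>0$. Let $\Omega$ be the union of the $O(3)$-orbits of the points on the forward trajectory of \eqref{ODE} starting at this operator. By \eqref{Qdiag}, $\lambda'=\lambda(2\lambda+b)$ and $b'=b(\lambda+b)$. The trace $u=3\lambda+b$ increases to infinity, so $\Omega$ is closed. The ratio $x=b/\lambda$ satisfies $x'=-x\lambda<0$, and
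\[
\frac{db}{du}=\frac{x+x^2}{6+4x+x^2}
\]
is increasing in $x>0$. Thus $b$ is a concave function of $u$, and this remains true if we extend the trajectory slightly backwards. Write $R^\circ$ for the traceless part of $R$, and put $G(R)=|R^\circ|^2-\frac23b(\tr R)^2$. Then $\Omega$ lies in the hypersurface $\{G=0\}$, which locally bounds the convex set $\{|R^\circ|\leq\sqrt{2/3}\,b(\tr R)\}$. Hence $\Omega$ is Bianchi-convex.

On $\Omega$ we have $dG(Q)=0$. Since $g$ is homogeneous, $\tr\Delta Rm=0$ and $\ip{Rm}{\Delta Rm}=-|\nabla Rm|^2$. So by \eqref{PDE}, the Ricci flow of $g$ satisfies $\frac d{dt}G(Rm)=-2|\nabla Rm|^2$ at $t=0$. This is negative because $g$ is not locally symmetric. The flow therefore leaves $\Omega$.
\end{proof}

\section{The maximum principle}

This section contains the proof of Theorem A. As in \cite{Ha,Be}, we push the curvature into the interior of $\Omega$ and examine the first contact with the boundary. Beitz pushes towards a multiple of $I$, which respects the second Bianchi identity. A general inward perturbation $w$ destroys that identity. We therefore keep a whole ball around $Rm+w$ inside $\Omega$. The room inside this ball allows us to restore the identity at the point of contact, at a cost which does not depend on the curvature of $\partial\Omega$.

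\begin{lem}\label{contact}
Let $U\subseteq\A$ be open, $O(n)$-invariant, weakly Bianchi-convex and invariant under \eqref{ODE}. Along a Ricci flow, let $w$ be a smooth field of algebraic curvature tensors and $r$ a smooth positive function, and put $c=Rm+w$. Let $t_0>0$. Suppose that $\overline B_r(c)\subseteq U$ at all $(x,t)$ near $(x_0,t_0)$ with $t<t_0$, and that at $(x_0,t_0)$ this ball contains a point $S\notin U$. Then at $(x_0,t_0)$ we have $B_r(c)\subseteq U$ and $S=c+r\nu$ with $|\nu|=1$, and
\begin{align}\label{key}
\ip\nu{\Box w}+\Box r\geq\ip\nu{Q(S)-Q(Rm)}-(c_n+1)^2\,\frac{(|\nabla w|+|\nabla r|)^2}r.
\end{align}
\end{lem}

\begin{proof}
We use a frame at $x_0$ which is parallel in time. At time $t_0$ we extend it by parallel transport along radial geodesics, and we use normal coordinates $x$ centred at $x_0$. Then $c$ takes values in $\A$, and its first derivatives and its Laplacian at $x=0$ agree with the covariant ones.

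Let $x$ be near $x_0$. Each point of the open ball at $(x,t_0)$, transported backwards in time, lies in the ball at slightly earlier times. It therefore belongs to $U$. This proves the first two assertions.

Let $S(t)$ solve \eqref{ODE} with $S(t_0)=S$. Since $U$ is invariant, $S(t)\notin U$ for $t\leq t_0$. Hence $|S(t)-c(x_0,t)|-r(x_0,t)\geq0$ for $t\leq t_0$ near $t_0$, with equality at $t_0$. Differentiating, we find
\begin{align}\label{time}
\ip\nu{\nabla_tc}+\partial_tr\geq\ip\nu{Q(S)}.
\end{align}

Now fix $t=t_0$ and put $\psi(x,Y)=|Y-c(x)|-r(x)$. This function is smooth near $(0,S)$, and $\psi(x,Y)<0$ implies $Y\in U$. In particular, $x\mapsto\psi(x,S)$ has a local minimum at $0$. So at $(0,S)$ we have
\begin{align}\label{min}
d_x\psi=0\qquad\text{and}\qquad\Hess\psi\big((v,0),(v,0)\big)\geq0\quad\text{for all }v\in\R^n.
\end{align}
The first equation says that $\ip\nu{\nabla_iRm}=-\ip\nu{\nabla_iw}-\nabla_ir$. By Lemma \ref{alg}(c), there is $P\in\B$ with $\ip\nu{P_i}=\ip\nu{\nabla_iRm}$ and $|P|\leq c_n(|\nabla w|+|\nabla r|)$. Then $T:=\nabla Rm-P$ lies in $\B$ and satisfies $\ip\nu{T_i}=0$.

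Choose the orthonormal basis so that $e_{m+1},\dots,e_n$ span the kernel of $T$. Then $T_1,\dots,T_m$ are linearly independent, so there is a linear map $\Lambda\colon\A\to\R^n$ with $\Lambda T_i=e_i$ for $i\leq m$. The function
\[
\phi(Y):=\psi\big(\Lambda(Y-S),Y\big)
\]
has gradient $\nu$ at $S$ by \eqref{min}, and it is an inner test function for $U$. Weak Bianchi-convexity gives $\sum_{i\leq m}\Hess\psi((e_i,T_i),(e_i,T_i))\geq0$. For $i>m$ the corresponding terms are non-negative by \eqref{min}. Therefore
\[
0\leq\sum_{i=1}^n\frac{d^2}{ds^2}\bigg|_{s=0}\psi(se_i,S+sT_i)\leq\frac1r\sum_{i=1}^n|T_i-\nabla_ic|^2-\ip\nu{\Delta c}-\Delta r.
\]
Since $T-\nabla c=-P-\nabla w$, we obtain
\[
\ip\nu{\Delta c}+\Delta r\leq(c_n+1)^2\,\frac{(|\nabla w|+|\nabla r|)^2}r.
\]
Subtracting this from \eqref{time} and using \eqref{PDE} yields \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $g_t$, $t\in[0,t_1]$, be a Ricci flow on $M$ such that $g_0$ satisfies $\Omega$. We assume that $M$ is compact or, in the closed case, that the flow is complete with $Rm$, $\nabla Rm$ and $\nabla^2Rm$ bounded. Let $K\subseteq\A$ be a closed ball about $0$ containing the $1$-neighbourhood of all values of $Rm$, and let $L$ be a Lipschitz constant for $Q$ on $K$.
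\medskip

\emph{The open case.} Take $w=0$ and $r=\eps e^{-(L+1)t}$, with $\eps\in(0,1)$ so small that $\overline B_r(Rm)\subseteq\Omega$ everywhere at $t=0$. If this inclusion ever fails, there is a first time at which it does, since $M$ is compact. Then \eqref{key} gives $-(L+1)r\geq-Lr$, which is absurd.
\medskip

\emph{The closed case.} The interior $U$ of $\Omega$ satisfies the hypotheses of Lemma \ref{contact}. Take $V$ and $\delta$ from Lemma \ref{field}, and put $W=V(Rm)$. This field is well defined since $V$ is equivariant. By the chain rule and \eqref{PDE}, the tensors $W$, $\nabla W$ and $\Box W$ are bounded, and $|\nabla_tRm|\leq C_1$ for some $C_1>0$.

There is a smooth proper function $\rho\colon M\to[1,\infty)$ whose gradient and Hessian are bounded uniformly in $t$. If $M$ is compact, take $\rho=1$. Otherwise, such a function exists for $g_0$, as it does on every complete manifold of bounded curvature \cite{Ta}. The bounds persist because the time derivatives of the metric and of the connection are bounded.

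Fix $\sigma_0\in(0,\delta]$ with $\sigma_0(\sup|W|+\delta)<\delta$, and put $t_*=\min\{t_1,\delta\sigma_0/(2C_1)\}$. For $b,\eps>0$ define
\[
\sigma=\eps e^{bt}\rho,\qquad w=\sigma W,\qquad r=\tfrac14\delta\sigma,\qquad D=\{(x,t)\in M\times[0,t_*]\mid\sigma\leq\sigma_0\}.
\]
The set $D$ is compact. We claim that, for a suitable $b$ independent of $\eps$,
\begin{align}\label{claim}
\overline B_r(Rm+w)\subseteq U\qquad\text{on }D.
\end{align}

First, \eqref{claim} holds at every point of $D$ where $\dist(Rm,\Omega)\leq\delta\sigma/2$. Indeed, let $R\in\Omega$ be a nearest point to $Rm$. Since $(Rm,W)$ is $\delta$-good, the open ball $B_{\delta\sigma}(R+\sigma W)$ lies in $\Omega$ and hence in $U$, and it contains $\overline B_r(Rm+w)$. Now $\dist(Rm,\Omega)\leq C_1t\leq\delta\sigma_0/2$ on $D$. So \eqref{claim} holds where $t=0$ and where $\sigma=\sigma_0$.

Suppose that \eqref{claim} fails somewhere, and choose such a point $(x_0,t_0)$ with $t_0$ minimal. Then $t_0>0$ and $\sigma(x_0,t_0)<\sigma_0$, so Lemma \ref{contact} applies. The contact point $S=Rm+w+r\nu$ satisfies $|S-Rm|\leq\sigma(|W|+\delta)<\delta$. We assert that
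\begin{align}\label{trans}
\ip\nu W\leq-\delta.
\end{align}
Otherwise there is $u\in B_\delta(W)$ with $\ip\nu u>0$. For small $s>0$, the point $S-su$ lies in $B_r(Rm+w)\subseteq\Omega$ and in $B_\delta(Rm)$. Then $(S-su)+sB_\delta(W)$ is an open subset of $\Omega$ containing $S$. This contradicts $S\notin U$.

With implied constants independent of $b$ and $\eps$, we have
\[
\Box w=b\sigma W+O(\sigma),\qquad\Box r=\tfrac14\delta b\sigma+O(\sigma),\qquad|\nabla w|+|\nabla r|+|Q(S)-Q(Rm)|=O(\sigma).
\]
Thus \eqref{key} and \eqref{trans} give $-\frac34\delta b\sigma\geq-C_2\sigma$, where $C_2$ is independent of $b$ and $\eps$. Taking $b>4C_2/(3\delta)$, we reach a contradiction. This proves \eqref{claim}.

Each point of $M\times[0,t_*]$ lies in $D$ once $\eps$ is small. Letting $\eps\to0$ in \eqref{claim} shows that $g_t$ satisfies $\Omega$ for $t\leq t_*$. The constants are uniform on $[0,t_1]$, so finitely many repetitions of the argument complete the proof.
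\end{proof}

\begin{bem}
Theorem A says nothing about closed sets with empty interior, such as lower-dimensional convex sets, to which Hamilton's theorem still applies. We do not know whether the cone condition can be replaced by the assumption that $\Omega$ is the closure of its interior.
\end{bem}

\section{The converse of the maximum principle}

In this section we construct solutions which leave a given set, and we deduce Theorem B and the two corollaries.

\begin{thm}\label{exit}
Let $U\subseteq\A$ be open, connected and $O(n)$-invariant. Suppose that $U$ is not weakly Bianchi-convex or is not invariant under \eqref{ODE}. Let $(M,\bar g)$ be a compact manifold satisfying $U$, and let $D\subseteq M$ be open and non-empty. Then for every sufficiently small $t>0$ there is a metric $g$ which satisfies $U$ and equals $\bar g$ outside $D$, but whose Ricci flow does not satisfy $U$ at time $t$. If $U$ is the interior of a closed set $\Omega$, then $g$ can be chosen so that its flow does not satisfy $\Omega$ at time $t$.
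\end{thm}

We use two results from the literature.

\emph{Local flexibility} \cite[Theorem 1.2 in the arXiv version]{BH}, applied to metrics and to a single point, says the following. Let $\bar g$ satisfy an open curvature condition $U$. Let $F_s$, $s\in[0,1]$, be a smooth family of metrics satisfying $U$ on an open neighbourhood $D'$ of a point $x_0$. Assume that $F_0=\bar g$ on $D'$ and that all $F_s$ have the same $1$-jet at $x_0$. Then there is a smooth metric on $M$ which satisfies $U$, equals $F_1$ near $x_0$, and equals $\bar g$ outside $D'$.

\emph{Continuous dependence} \cite{BGI} says the following. If the Ricci flow of a metric on a compact manifold exists on $[0,t_1]$, then so does the flow of every nearby metric, and these solutions depend continuously on their initial values in the $C^\infty$-topology. Bettiol and Krishnan \cite{BK23} used this to pass from non-negative to positive curvature, and our last step plays a similar role.

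The metric we need to insert into $M$ has curvature on $\partial U$ at one point, so local flexibility does not apply to it directly. We shall insert an interior approximation and then undo the approximation on a much smaller scale.

\subsection{Three local lemmas}

Under the hypotheses of Theorem \ref{exit}, there are $R\in\partial U$, an inner test function $\phi$ at $R$ with gradient $\nu:=\nabla\phi(R)$, and $T\in\B$ with $\ip\nu{T_i}=0$, such that
\begin{align}\label{gamma}
\gamma:=\ip\nu{Q(R)}-\sum_i\Hess_R\phi(T_i,T_i)>0.
\end{align}
If $U$ is not invariant under \eqref{ODE}, this follows from Lemma \ref{bony} with $T=0$. Otherwise, take a large multiple of a $T$ which violates Definition \ref{defweak}. We fix these data.

A \emph{framed germ} is a metric $g=g_{\rm eu}+O(|x|^2)$ near $0\in\R^n$ with $Rm_g(0)=R$, together with a smooth orthonormal frame which is the standard one at $0$. We write $R_g(x)\in\A$ for the curvature in this frame. For a small symmetric $2$-tensor field $k$, we write $R_{g+k}$ for the curvature of $g+k$ in the frame obtained from that of $g$ by the Gram--Schmidt process.

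\begin{lem}\label{germ}
There is a framed germ $\hat g$ such that $\phi(R_{\hat g}(x))\leq0$ near $0$, and such that $Y:=(\Delta Rm_{\hat g}+Q(Rm_{\hat g}))(0)$ satisfies $\ip\nu Y>0$.
\end{lem}

\begin{proof}
Put $\hat g=g_{\rm eu}+q_R+h_3+h_4$. Here $h_3$ has degree three and $\Lin h_3=T$, as in Lemma \ref{jets}(b), and $h_4$ has degree four. Use the frame which is parallel along geodesics through $0$. The coordinates $x$ differ from normal coordinates by $O(|x|^3)$, so
\[
R_{\hat g}(x)=R+T(x)+\tfrac12\nabla^2_{x,x}Rm_{\hat g}+O(|x|^3).
\]
The quadratic term is $\Lin h_4(x)$ plus a term independent of $h_4$. Since $\ip\nu{T(x)}=0$, Lemma \ref{jets}(c) lets us choose $h_4$ so that
\[
\phi(R_{\hat g}(x))=-\frac\gamma{4n}|x|^2+O(|x|^3).
\]
Taking the Laplacian at $0$ gives $\ip\nu{\Delta Rm_{\hat g}}+\sum_i\Hess_R\phi(T_i,T_i)=-\gamma/2$. By \eqref{gamma}, $\ip\nu Y=\gamma/2$.
\end{proof}

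\begin{lem}\label{pert}
For each framed germ $g$ there is a constant $C$ such that
\[
\phi(R_{g+k})\leq\phi(R_g)+\ip\nu{\Lin k}+C\big(|k|+|\partial k|+|x||\partial^2k|+|\partial^2k|^2\big)
\]
at $x$, whenever $|x|$ and the $2$-jet of $k$ at $x$ are sufficiently small.
\end{lem}

\begin{proof}
We have $R_{g+k}=\alpha(x,k,\partial k)+\beta(x,k)\partial^2k$ with smooth $\alpha$ and $\beta$, where $\alpha(x,0,0)=R_g(x)$ and $\beta(0,0)\partial^2k=\Lin k$. Hence $R_{g+k}=R_g+\Lin k+O(|k|+|\partial k|+|x||\partial^2k|)$. Now expand $\phi$ about $R_g(x)$, where its gradient is $\nu+O(|x|)$.
\end{proof}

\begin{lem}\label{bump}
There are symmetric $2$-tensor fields $h$ and $q$ on $\R^n$ and a constant $c>0$ with the following properties. The field $h$ is smooth with compact support, $q$ is homogeneous of degree two, $h-q=O(|y|^6)$ at $0$, and
\[
\ip\nu{\Lin q}=1,\qquad\ip\nu{\Lin h(y)}\leq1-c\min\{|y|^4,1\}\quad\text{for all }y\in\R^n.
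\]
\end{lem}

\begin{proof}
Choose orthonormal coordinates $y=(y_1,y')$ with $e_1\in X_\nu$. By \eqref{symbol}, a suitable constant tensor $k_0$, a multiple of some $\eta\otimes\eta$, satisfies $\ip\nu{\Lin(fk_0)}=\sum a_{ij}\partial_i\partial_jf$ for all functions $f$, with constants $a_{ij}$ and $a_{11}=1$.

Take $\chi\in C_c^\infty(\R^{n-1})$ with $\chi(z)=1-|z|^4$ near $0$ and $0\leq\chi<1$ away from $0$. Take $\beta\in C_c^\infty(\R)$ with $\beta(0)=\beta'(0)=0$, $\beta''(s)=1-s^4$ near $0$, and $\beta''<1$ away from $0$. To construct $\beta$, integrate twice a compactly supported function with the properties required of $\beta''$. The result grows linearly, so cutting it off on a large scale $\Lambda$ changes the second derivative only far out and only by $O(1/\Lambda)$.

For $\kappa\in(0,1)$ put $z=\kappa y'$, $f(y)=\beta(y_1)\chi(z)$ and $m=\min\{|(y_1,z)|^4,1\}$. The function $1-\beta''\chi$ is positive away from the origin. It equals $1$ outside a compact set and $y_1^4+|z|^4-y_1^4|z|^4$ near the origin. Hence $1-\beta''\chi\geq c_0m$ for some $c_0>0$. Near the origin, $\beta'\partial\chi=O(|y_1||z|^3)$ and $\beta\,\partial^2\chi=O(y_1^2|z|^2)$, so both are $O(m)$ everywhere. Therefore
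\[
\sum a_{ij}\partial_i\partial_jf\leq\beta''\chi+C\kappa m\leq1-(c_0-C\kappa)m,
\]
with $c_0$ and $C$ independent of $\kappa$. Fix $\kappa<c_0/C$, and note that $m\geq\kappa^4\min\{|y|^4,1\}$. Then $h=fk_0$ and $q=\frac12y_1^2k_0$ have the stated properties.
\end{proof}

\subsection{The construction on a compact manifold}

\begin{proof}[Proof of Theorem \ref{exit}]
Choose normal coordinates for $\bar g$ centred at a point $x_0\in D$. Let $\hat g$ and $Y$ be as in Lemma \ref{germ}, and let $h$ and $q$ be as in Lemma \ref{bump}, with $h$ supported in $\{|y|<N\}$.
\medskip

\emph{Step 1: a metric touching $\partial U$ at exactly one point.} For small $\theta,\ell>0$, put $y=x/\ell$ and $k(x)=\theta\ell^2(h-q)(y)$. For $|y|\leq N$, Lemma \ref{bump} gives
\[
|k|+|\partial k|\leq C\theta\ell|y|^4,\qquad|\partial^2k|\leq C\theta|y|^4,\qquad\ip\nu{\Lin k}\leq-c'\theta|y|^4.
\]
By Lemmas \ref{germ} and \ref{pert}, it follows that
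\begin{align}\label{inner}
\phi(R_{\hat g+k})\leq-\theta|y|^4\,(c'-C'\ell-C'\theta)\qquad\text{for }|y|\leq N.
\end{align}
The constants $C,C',c'>0$ do not depend on $\theta$ or $\ell$. Fix $\theta$ so small that $C'\theta<c'/2$ and that $R_1:=R-\theta\Lin q$ lies in $U$. This is possible because $\phi(R_1)=-\theta+O(\theta^2)$.

Since $U$ is connected, there is a smooth path $R_s$ in $U$ from $R_0:=Rm_{\bar g}(x_0)$ to $R_1$. The tensors
\[
F_s=(1-s)\bar g+s(\hat g-\theta q)+q_{R_s-(1-s)R_0-sR_1}
\]
have the Euclidean $1$-jet at $0$ and curvature $R_s$ there. So they are metrics satisfying $U$ on a common neighbourhood $D'\subseteq D$ of $x_0$. Local flexibility yields a metric $g'$ on $M$ which satisfies $U$, equals $\bar g$ outside $D$, and equals $\hat g-\theta q$ near $x_0$.

Now choose $\ell$ so small that $C'\ell<c'/2$ and that $g'=\hat g-\theta q$ on $\{|x|\leq N\ell\}\subseteq D$. Define
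\[
g_*:=g'+\theta\ell^2h(x/\ell).
\]
This equals $\hat g+k$ on $\{|x|\leq N\ell\}$ and $g'$ elsewhere. By \eqref{inner}, $g_*$ satisfies $U$ at every point except $x_0$, and $\phi(R_{g_*})\leq0$ near $x_0$. Since $k=O(|x|^6)$, the metric $g_*$ has curvature $R$ at $x_0$, and $\Delta Rm+Q(Rm)=Y$ there.
\medskip

\emph{Step 2: moving into $U$.} Let $\zeta$ be a cut-off function, supported in the intersection of $D$ with the chart and equal to $1$ near $x_0$. For small $V\in\A$ put $g^V=g_*+\zeta q_V$. Let $\kappa=\ip\nu Y/(2|Y|)$ and
\[
\mathcal C=\{V\neq0\mid\ip\nu V\leq-\kappa|V|\}.
\]
For small $V\in\mathcal C$, Lemma \ref{pert} applied to $g_*$ gives $\phi(R_{g^V})\leq|V|(-\kappa+C|x|+C|V|)$ near $x_0$. This is negative on a fixed ball about $x_0$. Outside that ball, $g^V$ satisfies $U$ for small $V$ by compactness. Hence $g^V$ satisfies $U$ for all sufficiently small $V\in\mathcal C$.
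\medskip

\emph{Step 3: reaching a prescribed tensor.} Let $\Psi(V,t)\in\A$ be the curvature at $x_0$ and time $t$ of the Ricci flow starting at $g^V$. We express it in the frame which is parallel in time and standard at $t=0$. By continuous dependence, $\Psi$ is defined and continuous for small $V$ and $t\geq0$, and $\partial_t^2\Psi$ is bounded. We have $\Psi(V,0)=R+V$, and $\partial_t\Psi(V,0)=Y+O(|V|)$ by \eqref{PDE}. Thus
\[
|\Psi(V,t)-R-V-tY|\leq C_0\,(t|V|+t^2).
\]
Put $C_1=1+C_0(|Y|+2)$. Let $t>0$ be small, and let $S\in\A$ satisfy $|S-R|\leq t^2$. Then $V\mapsto V-\Psi(V,t)+S$ maps $\overline B_{C_1t^2}(-tY)$ into itself. By Brouwer's theorem, this ball contains a $V$ with $\Psi(V,t)=S$. For small $t$ the ball lies in $\mathcal C$, so $g:=g^V$ satisfies $U$ by Step 2.

The choice $S=R\notin U$ proves the first assertion. If $U$ is the interior of a closed set $\Omega$, then $R\in\partial\Omega$, so we may choose $S\notin\Omega$.
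\end{proof}

\begin{proof}[Proof of Theorem B]
Theorem A shows that (iii) implies (i), and (i) trivially implies (ii). The set $\Omega$ is either $U$ or the closure of $U$. So if (iii) fails, then $U$ is not weakly Bianchi-convex or is not invariant under \eqref{ODE}. In that case (ii) fails by Theorem \ref{exit}.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary C]
The set is weakly Bianchi-convex and satisfies the cone condition. Its interior is convex, hence connected. Averaging an interior point over $O(n)$ shows that the interior contains a multiple of $I$. Compact manifolds of any given constant curvature exist in every dimension (see \cite{Borel} for negative curvature). So Theorem B applies.
\end{proof}

\begin{proof}[Proof of Corollary D]
In each case, the non-strict condition defines a closed convex cone $\Omega$. Its interior is given by the strict condition and contains $I$. By Theorem \ref{exit}, it suffices to show that $\Omega$ is not invariant under \eqref{ODE}. For this we exhibit $R\in\Omega$ and a linear functional, non-negative on $\Omega$, which vanishes at $R$ and is negative at $Q(R)$.
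\medskip

(a) We use a tensor from Richard's survey \cite[Section 2.1]{Ri}. Let $P\in\mathcal A_4$ be the curvature tensor of $\mathbb{CP}^2$, scaled so that its values on unit decomposable bivectors fill $[1,4]$. Then $P=2I+W$ with $W$ a Weyl tensor. Applying \eqref{PDE} to the Fubini--Study metric, whose Einstein constant is $6$, gives $Q(P)=6P$. By \eqref{QI}, $Q(W)=6W$. The tensor $R=I+W$ has non-negative sectional curvature and vanishes on some plane. On that plane, $Q(R)=3I+6W$ takes the value $-3$. For $n>4$, extend $R$ by zero.
\medskip

(b) Take $R$ diagonal with $k_{12}=-1$, $k_{13}=1$, $k_{24}=3$ and all other entries zero. Its Ricci eigenvalues are a positive multiple of $(0,2,1,3,0,\dots,0)$. By \eqref{Qdiag}, $\sum_jQ_{1j}=1+1-3<0$.
\medskip

(c) A diagonal tensor with entries in $[\delta,1]$ belongs to $\Omega$. We take $k_{12}=1$ and $k_{34}=\delta$, and use the functional $k_{34}-\delta k_{12}$. For $n=4$, let all other entries be $\delta$. Then
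\[
Q_{34}-\delta Q_{12}=3\delta^2-\delta(1+2\delta^2)=-\delta(1-\delta)(1-2\delta),
\]
which is negative for $\delta\in(0,\frac12)$. For $n\geq5$, let $k_{14}=k_{24}=\delta$ and $k_{3j}=k_{4j}=\delta$ for $j\geq5$, and let all remaining entries be $1$. Then $Q_{12}=n-2+\delta^2$ and $Q_{34}=2\delta+(n-3)\delta^2$. Hence
\[
Q_{34}-\delta Q_{12}=-\delta(1-\delta)(n-4-\delta),
\]
which is negative for all $\delta\in(0,1)$.
\end{proof}

\end{document}
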